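\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ta}{\mathfrak{a}}
\newcommand{\tW}{\tilde W}
\newcommand{\rem}{{\tt rem}}
\newcommand{\sech}{\operatorname{sech}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title{Adiabatic shoaling of solitary water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We follow a small solitary wave over a slowly varying bottom in the two-dimensional irrotational Euler equations, with a free surface and no surface tension. The depth may change by any factor. If the slope $\delta$ is small enough, the solution stays smooth for times of order $1/\delta$ and remains within $O(\delta)$ of the solitary wave that has the local depth and the initial energy. To leading order its height is therefore inversely proportional to the depth, as Boussinesq predicted in 1872. We also identify the shelf which the wave leaves behind. No a priori bound on the solution is assumed.
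\end{abstract}

\section{Introduction}

A wave that runs into shallower water grows taller, and finding the rate of growth is one of the oldest questions about water waves. We take it up for a solitary wave of the full equations of motion. Set gravity equal to $1$ and let the fluid fill $\Omega=\{-D(x)<z<\eta(t,x)\}$. If $w$ is the $x$-derivative of the surface value of the velocity potential, the stream function solves
\begin{equation}\label{stream}
\Delta\Psi=0\ \text{ in }\Omega,\qquad \Psi=0\ \text{ on }z=-D,\qquad \Psi_z-\eta_x\Psi_x=w\ \text{ on }z=\eta .
\end{equation}
Write $\K w$ for the surface value of $\Psi$, and $(Z,B)$ for that of the velocity $(\Psi_z,-\Psi_x)$. The state $U=(\eta,w)$ evolves by
\begin{equation}\label{WW}
U_t+\partial_x\N(U,D)=0,\qquad \N=\Big(\K w,\ \eta+Zw-\tfrac12(Z^2+B^2)\Big).
\end{equation}
This is Zakharov's Hamiltonian system: $\N=J\nabla\Ha$, where $J$ exchanges the two components and $\Ha=\frac12\int(\eta^2+w\K w)\,dx$. Our bottom is $D=h_\delta(x):=h(\delta x)$ with $\delta$ small.

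For linear long waves the height is proportional to $h^{-1/4}$, which is Green's law. Boussinesq \cite{Bo} argued that a solitary wave keeps its energy while adjusting its shape to the depth, so that its height is proportional to $h^{-1}$. Grimshaw \cite{Gri} and Johnson \cite{Jo} recovered this law from formal expansions. A wave that keeps its energy cannot also keep its mass. The difference goes into a long, low shelf and a reflected wave, which were described formally by Miles \cite{Mi} and by Knickerbocker and Newell \cite{KN}.

Rigorous results on slowly modulated solitons concern model equations. They are due to Dejak and Sigal \cite{DS}, Holmer \cite{Ho} and Mu\~noz \cite{Mu} for equations of KdV type, and to de Laire et al.\ \cite{LGMMP} for Boussinesq systems. For water waves with surface tension, Mart\'inez \cite{Ma} constructs a solution which resembles a solitary wave until it meets the change in the bottom. The justification of variable-depth long-wave models \cite{AL,Is,La13} covers waves of height $\eps^2$ for times of order $\eps^{-3}$; for large-time existence see also \cite{FM}. But $\eps^{-3}$ is the time that the wave needs to adjust its shape, and Boussinesq's law concerns slopes that take much longer to cross. On such time scales the basic result is the linear stability theorem of Pego and Sun \cite{PS} for a flat bottom, extended to transverse perturbations in \cite{RS}. To our knowledge neither the law nor the existence of the solution during the crossing has been proved for \eqref{WW}.

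We prove both. Fix a profile $h$ and a small solitary wave, and let $\delta\to0$. The solution exists on any interval $0\le t\le T_1/\delta$ and has the form
\[
U=(\text{solitary wave with the local depth and the initial energy})+\delta\,(\text{shelf})+\text{error},
\]
where the error is $O(\delta)$ near the wave and $O(\delta^2)$ away from it. The precise statement is Theorem \ref{thm:main}.

The plan of the proof comes from the work of Hoffman and Wayne \cite{HW} on collisions in the Fermi--Pasta--Ulam lattice. They showed that a stability theorem can carry a wave through an interaction if two things are done. First, the tolerance and the amplification constant of the theorem are bounded by powers of the small parameter. For this the localized and the non-localized parts of the perturbation are estimated separately. Second, explicit correctors push the error made by the interaction below that tolerance. Here the bottom takes the place of the second wave, and the small parameter is $\delta$. We treat three regions:
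\begin{enumerate}
\item Ahead of the wave, the perturbation obeys a virial inequality, because the wave outruns all linear waves.
\item Near the wave, it decays in an exponentially weighted norm.
\item Behind the wave, it is controlled by the energy alone.
\end{enumerate}
Two difficulties have no counterpart in \cite{HW}. The neutral modes form a Jordan block, and a perturbation of size $\delta$ of such a block could grow like $e^{\sqrt\delta\,t}$, which is far too much at $t\sim1/\delta$. We remove both modes using time translation and conservation of energy, which remain exact over any bottom. Also, \eqref{WW} is quasilinear, and the usual bound on high Sobolev norms grows exponentially. We replace it by a polynomial bound, using the fact that short waves cross the solitary wave only once.

The theorem does not cover large waves or breaking, it says nothing about times $t\gg1/\delta$, and it does not quantify how small $\delta$ must be in terms of the amplitude. These questions remain open.

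\section{Main Results}

Our hypothesis on the bottom is
\begin{itemize}
\item {\bf H1} \qquad $h\in C^\infty(\R)$, \quad $h>0$, \quad $h-1$ has compact support in $(0,\infty)$.
\end{itemize}
We follow the wave over a bounded range of $\delta x$, so compact support does not restrict the shape of the slope. Put $h_-=\min h$ and $h_+=\max h$. We use the spaces
\[
\Y^s=H^s\times H^{s-1/2},\qquad \Y=\Y^0,\qquad \Y^s_a=\{W:e^{ay}W\in\Y^s\},\qquad \V^s=H^s\times H^{s-1}.
\]

For a variation $V=(\zeta,\dot w)$ of $U$, the good unknown is $W=\Gamma V=(\zeta,\omega)$ with $\omega=\dot w-\partial_x(B\zeta)$. The shape derivative formula \cite{La05,La13} reads
\begin{equation}\label{dN}
d\N\,V=\big(n,\ Z\omega+Bn_x+(1+ZB_x)\zeta\big),\qquad n=\K\omega+Z\zeta .
\end{equation}
Hence the linearization of \eqref{WW} about a solution is
\begin{equation}\label{lin}
W_t=\A W:=-\partial_x\big(Z\zeta+\K\omega,\ Z\omega+\ta\zeta\big),\qquad \ta=1+B_t+ZB_x .
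\end{equation}
We rely on three known facts.
\begin{itemize}
\item {\bf P1} (\cite{Be}, \cite[Theorem 5.1]{PS}, \cite[Theorem 1.1]{RS}.) For small $\eps>0$ and $c=(1-\eps^2)^{-1/2}$ there is an even solitary wave $U_c(x-ct)$ on depth $1$. It is smooth in $(y,c)$, and all its derivatives are $O(e^{-\eps|y|})$. Moreover $|\partial_y^jU_c|\le C_j\eps^2e^{-\eps|y|}$, and as $\eps\to0$ both components of $\eps^{-2}U_c(\cdot/\eps)$ tend to $\sech^2(\sqrt3\,y/2)$ in $H^1$.
\item {\bf P2} (\cite[Theorem 3.1]{PS}.) Fix $\alpha\in(0,\frac12]$, let $\eps$ be small and put $a=\alpha\eps$. Then $\A_0=c\partial_y+\A$, taken at $U_c$, generates a semigroup on $\Y_a$ and has domain $\Y^1_a$. Its only spectrum with $\operatorname{Re}\lambda\ge0$ is an isolated eigenvalue $0$ of algebraic multiplicity two. If $Q$ is the complementary spectral projection, then $\|e^{t\A_0}Q\|\le Ke^{-\beta t}$ for some $K,\beta>0$ depending on $\eps$ and $\alpha$.
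\item {\bf P3} (\cite{La05}, \cite[Chapter 4]{La13}, \cite{ABZ}.) Data in $H^\infty$ for which $h_\delta+\eta$ and $\ta$ have positive lower bounds give a unique smooth solution with values in $H^\infty$. It continues as long as such lower bounds persist and its $H^s$ norm stays bounded, for one sufficiently large absolute $s$.
\end{itemize}
Pego and Sun use $\partial_y^{-1}\omega$ as the second unknown. This is equivalent, since $\partial_y$ is an isomorphism between the weighted spaces.

By scaling, the wave of speed $v$ on constant depth $D$ is
$U_{v,D}(y)=(D\eta_c(y/D),\sqrt D\,w_c(y/D))$ with $c=v/\sqrt D$. Its energy is $\E(v,D)=D^3\E(c,1)$, and $\partial_v\E>0$ by Lemma \ref{lem:flat} below. Given the incident wave $U_c$, define the \emph{adiabatic path} in the slow time $T=\delta t$ by
\begin{equation}\label{path}
X_0'=v,\qquad D=h(X_0),\qquad \E(v,D)=\E(c,1),\qquad X_0(0)=0,
\end{equation}
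and put $U^0(T)=U_{v(T),D(T)}$. By {\bf P1}, $\E(c,1)$ is asymptotic to a multiple of $\eps^3$. So the path exists for small $\eps$, and the local parameter $\eps_D=(1-D/v^2)^{1/2}$ satisfies
\begin{equation}\label{epsD}
\eps_D=(1+o(1))\,\eps/D\qquad\text{as }\eps\to0 .
\end{equation}
Let $\mathbb A(D)(\eta,w)=(Dw,\eta)$. The \emph{shelf} $S_1(\bar x,T)$ solves the linear shallow water system in the region $\bar x<X_0(T)$:
\begin{equation}\label{shelf}
\begin{gathered}
\partial_TS_1+\partial_{\bar x}\big(\mathbb A(h(\bar x))S_1\big)=0,\qquad S_1(\cdot,0)=0,\\
(\mathbb A(D)-v)\,S_1(X_0(T),T)=\frac{d}{dT}\int U^0\,dy .
\end{gathered}
\end{equation}
Both components are prescribed on the boundary because $v>\sqrt D$.

\begin{thm}\label{thm:main}
Assume {\bf H1}. There is an $\eps_0>0$ such that for each $0<\eps<\eps_0$ and $T_1>0$ there are positive constants $\delta_0,\kappa,C$ with the following property. For $0<\delta<\delta_0$, the solution of \eqref{WW} over the bottom $h_\delta$ with $U(0)=U_c$ exists and is smooth for $0\le t\le T_1/\delta$. There is a function $\tau(t)$ with $|\tau(t)-X_0(\delta t)/\delta|\le C$ such that, with $y=x-\tau(t)$ and $T=\delta t$,
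\begin{equation}\label{main1}
\big|U(t,x)-U^0(T)(y)-\delta\,\mathbf 1_{\{\delta x<X_0(T)\}}S_1(\delta x,T)\big|\le C\delta\big(\delta+e^{-\kappa|y|}\big),
\end{equation}
and $\|U(t)-U^0(T)(\cdot-\tau(t))\|_{L^2}\le C\delta^{1/2}$. In particular
\begin{equation}\label{law}
\max_x\eta(t,x)=\frac{(1+o(1))\,\eps^2}{h(X_0(\delta t))}+O(\delta),
\end{equation}
where $o(1)\to0$ as $\eps\to0$, uniformly in $t$ and $\delta$.
\end{thm}

Formula \eqref{law} is Boussinesq's law. The sharper statement is \eqref{path}, in which the energy of the exact Euler solitary wave is conserved and no long-wave approximation is made. The profile $h$ need not be monotone.

Theorem \ref{thm:main} follows from a stability theorem and an approximation theorem. Call a family of smooth functions $(U^a,\tau)$ on $[0,T_1/\delta]$ an \emph{approximate solution of order $N$} if for every $n$, uniformly in $t$,
\begin{equation}\label{app}
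\begin{gathered}
\|U^a-U^0(\cdot-\tau)\|_{W^{n,\infty}}+|\delta\tau-X_0|+|\dot\tau-v|=O(\delta),\\
\|U^a-U^0(\cdot-\tau)\|_{H^n}=O(\delta^{1/2}),\qquad
\|U^a_t+\partial_x\N(U^a,h_\delta)\|_{H^n}=O(\delta^N).
\end{gathered}
\end{equation}
Below, $k$ is an absolute integer fixed in Section 3.1.

\begin{thm}\label{thm:stab}
Assume {\bf H1}, let $\eps$ be small and let $T_1>0$. There is an $N$ with the following property. Let $(U^a,\tau)$ be an approximate solution of order $N$ and let $\delta$ be small enough. If $U(0)\in H^\infty$ and $\|U(0)-U^a(0)\|_{H^k}\le\delta^N$, then the solution of \eqref{WW} exists on $[0,T_1/\delta]$ and satisfies $\|U-U^a\|_{H^{k-2}}\le\delta^2$ there.
\end{thm}

\begin{thm}\label{thm:app}
Assume {\bf H1}, let $\eps$ be small and let $T_1>0$. For every $N$ there is an approximate solution of order $N$ which equals $U_c$ at $t=0$ and satisfies \eqref{main1}.
\end{thm}

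\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $N$ from Theorem \ref{thm:stab} and $U^a$ from Theorem \ref{thm:app}. Then $U-U^a=O(\delta^2)$ in $L^2\cap L^\infty$, which gives \eqref{main1} and the $L^2$ bound. By {\bf P1} the height of $U^0$ is $(1+o(1))D\eps_D^2$, so \eqref{law} follows from \eqref{epsD}.
\end{proof}

The same proof applies to all smooth data within $\delta^N$ of $U_c$ in $H^k$.

Before turning to the proofs we recall the methods on which they draw. The energy--momentum functional of a gravity solitary wave is infinitely indefinite, so constrained minimization is not available. Exponential weights were introduced by Pego and Weinstein \cite{PW}, and Friesecke and Pego \cite{FP} combined them with convexity of the energy. Mizumachi \cite{Miz} admitted non-localized perturbations by adding a virial inequality in the manner of Martel and Merle \cite{MM}, and it is his splitting that \cite{HW} makes quantitative. In \cite{Miz,HW} the non-localized part is a small exact solution. We use a spatial cutoff instead, as do recent arguments that pair a virial inequality with a smoothing estimate, such as \cite{BCM}. The weight in our top-order estimate is of the kind used by Doi \cite{Doi}. Working with approximate solutions of arbitrarily high order goes back to Grenier \cite{Gre}; see \cite{MRT} for capillary--gravity waves.

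We now fix the parameters. With $\alpha$ as in {\bf P2}, put
\[
d=\frac{\eps}{2h_+^2},\qquad a=a(T)=\frac{\alpha\eps_D}{D},\qquad b=\frac{4\alpha\eps}{h_-^2},\qquad \sigma(y)=\eps^2\sech(dy).
\]
By scaling, {\bf P2} holds at $U^0(T)$ with exponent $a(T)$. The letter $C_0$ denotes constants that depend only on $h$. We choose $\alpha$ small depending only on $h$, and then $\eps$ small. By \eqref{epsD} we may assume
\begin{equation}\label{par}
\frac{\alpha\eps}{C_0}\le a\le\frac b2,\qquad 8b\le d,\qquad v-\sqrt D\ge\frac{\eps^2}{C_0},\qquad |\partial_y^jU^0|\le C_0\sigma\quad(j\le k).
\end{equation}

\section{Coordinates for the Flow Near a Shoaling Wave}

\subsection{Weighted Estimates}

A \emph{weight} of rate $\kappa$ is a smooth function $\rho>0$ with $|\rho'|\le\kappa\rho$ and $|\rho^{(i)}|\le C_i\rho$ for $i\ge2$. For the weights we use, the $C_i$ are absolute. We regard the bottom as a third unknown and write $\bU=(\eta,w,D)$. We restrict $\bU$ to the convex set where $h_-\le D\le h_+$, $|\eta|\le h_-/2$ and $|\eta_x|+|D_x|\le1$. Using \eqref{WW} to eliminate time derivatives, we regard $\ta$ and $\ta_t$ as functions of $\bU$.

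\begin{lemma}\label{lem:ell}
There are a $\kappa_0>0$, depending only on $h$, and an absolute integer $r$ such that the following hold whenever the rates of the weights involved add up to at most $\kappa_0$. The constants depend on $h$, $n$, $j$ and a bound for $\|\bU\|_{W^{n+r,\infty}}$.
\begin{enumerate}
\item[(a)] If $\Psi$ solves \eqref{stream} with datum $\omega$, then $\|\rho\nabla\Psi\|_{L^2(\Omega)}$ is equivalent to $\|\rho\omega\|_{H^{-1/2}}$. For $-\frac12\le s\le n$ and $j\ge0$,
\[
\|\rho\rho_1\cdots\rho_j\,d^j\K[\bV_1,\dots,\bV_j]\omega\|_{H^{s+1}}\lesssim\|\rho\omega\|_{H^s}\prod_i\|\rho_i\bV_i\|_{W^{n+r,\infty}} .
\]
\item[(b)] Let $\G(\bU)$ be one of $\N$, $Z$, $B$, $\ta-1$, $\ta_t$, or the velocity field pulled back to a flat strip. For $j\ge1$ and $p\in\{2,\infty\}$,
\[
\|\rho_1\cdots\rho_j\,d^j\G[\bV_1,\dots,\bV_j]\|_{W^{n,p}}\lesssim\|\rho_1\bV_1\|_{W^{n+r,p}}\prod_{i\ge2}\|\rho_i\bV_i\|_{W^{n+r,\infty}} .
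\]
\item[(c)] If $\chi'$ is a weight, then $\|\rho[\chi,\K]\omega\|_{H^{1/2}}\lesssim\|\rho\chi'\omega\|_{H^{-1/2}}$.
\item[(d)] If $q=0$ on the surface and $\iint\nabla q\cdot\nabla\Theta=\iint G\cdot\nabla\Theta$ for all $\Theta$ vanishing there, then $\|\rho q\|_{H^1(\Omega)}\lesssim\|\rho G\|_{L^2(\Omega)}$. If $q$ is harmonic, equals $g$ on the surface and has zero normal derivative on the bottom, then $\|\rho q\|_{L^2(\Omega)}\lesssim\|\rho g\|_{H^{-1/2}}$.
\end{enumerate}
\end{lemma}

The proof is in the Appendix. Every $\G$ in (b) vanishes when $U=0$, whatever the bottom. We fix $k\ge2r+12$ so large that {\bf P3} holds with $s=k-2$.

\subsection{Estimates at Constant Depth}

Define $\Lambda(\bU)=(\N_2-B\partial_x\N_1,\ \N_1)$, so that $\langle\Lambda,\Gamma V\rangle=\langle\nabla\Ha,V\rangle$. At a solitary wave $U_{v,D}$ write $\Lambda_0$ for $\Lambda$, and put
\[
\A_0=v\partial_y+\A,\qquad \xi_1=\Gamma\partial_yU_{v,D},\qquad \xi_2=\Gamma\partial_vU_{v,D}.
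\]
Let $\Sc$ be the space of smooth functions all of whose derivatives are $O(e^{-\kappa|y|})$ for every $\kappa<d/2$. Fix a smooth $\theta$ equal to $1$ for $y\le-1$ and to $0$ for $y\ge1$.

\begin{lemma}\label{lem:flat}
At each small solitary wave the following hold.
\begin{enumerate}
\item[(a)] The kernel of $\A_0$ is spanned by $\xi_1$, its range is $\ker\Lambda_0$, and $\langle\Lambda_0,\xi_2\rangle=\partial_v\E>0$.
\item[(b)] $Q$ is bounded on $\Y_a^{-1}$, and $e^{t\A_0}Q$ decays exponentially on that space.
\item[(c)] Along the path \eqref{path}, let $g(T)\in\Sc$ be smooth in $T$ with $\langle\nabla\Ha(U^0),g\rangle=0$. Then there are $\Phi(T)\in\Sc$ and $s(T)\in\R^2$, smooth in $T$ and zero whenever $g(T)=0$, such that
\[
\partial_y\big(d\N(U^0,D)-v\big)(\Phi+\theta s)=g .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Differentiating $vU_{v,D}=\N(U_{v,D},D)$ gives $\A_0\xi_1=0$ and $\A_0\xi_2=-\xi_1$. By {\bf P2} these vectors span the generalized kernel. So the kernel is one-dimensional, and the range has codimension one and does not contain $\xi_2$. Conservation of energy gives $\langle\Lambda_0,\A_0W\rangle=0$, and $\Lambda_0\neq0$. Hence the range is $\ker\Lambda_0$ and $\partial_v\E\ne0$. The sign is positive because $\E>0$ and $\E\to0$ as $v\downarrow\sqrt D$.

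(b) Write $\A_0=\partial_y\big((v-Z)\,\cdot\,\big)+\A_1$. By Lemma \ref{lem:ell}(a), $\A_1$ maps $\Y^s_a$ to $\Y_a^{s-1/2}$ for $s\ge0$. The operator $P=(v-Z)^{-1}\partial_y^{-1}$ maps $\Y^s_a$ to $\Y^{s+1}_a$, and $\A_0P=I+\A_1P$. Therefore
\[
g=\A_0\,P(I-\A_1P)g+(\A_1P)^2g ,
\]
where $P(I-\A_1P)$ and $(\A_1P)^2$ are bounded from $\Y_a^{-1}$ to $\Y_a$. It follows that $\|(1-\A_0)^{-1}g\|_{\Y_a}\lesssim\|g\|_{\Y_a^{-1}}$. The reverse inequality holds because $\A_0$ maps $\Y_a$ to $\Y_a^{-1}$. The resolvent commutes with $Q$ and with the semigroup, so (b) follows from {\bf P2}.

(c) The map $\Gamma$ preserves $\Sc$ and $\Sc+\theta\R^2$, so it suffices to solve $\A_0W=\tilde g:=-\Gamma g$ in the latter space. By (a) there is a unique solution $W\in\Y_a^1$ with $\langle\xi_1,W\rangle=0$. The identity $W=P(\tilde g-\A_1W)$ puts it in every $\Y^s_a$.

Write $\A_0=\partial_y\mathcal L$. The limit $\mathcal L_\infty$ of $\mathcal L$ at infinity is a Fourier multiplier with determinant $v^2-\tanh(D\xi)/\xi$. The function $\tanh(D\xi)/\xi$ is the transform of a positive even kernel. For $|\operatorname{Im}\xi|\le d$ its modulus is therefore at most $\tan(Dd)/d<v^2$, and the symbol of $\mathcal L_\infty^{-1}$ is bounded and analytic in that strip. Now
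\begin{equation}\label{inv}
W=\mathcal L_\infty^{-1}\Big(-\int_y^\infty\tilde g-(\mathcal L-\mathcal L_\infty)W\Big).
\end{equation}
The integral lies in $\Sc+\theta\R^2$. The last term lies in $\Sc$ by Lemma \ref{lem:ell}, since $a\le d/2$. For a multiplier $M$ as above, $M\theta-M(0)\theta$ is obtained by applying $(M(\xi)-M(0))/(i\xi)$ to $\theta'$, and so lies in $\Sc$. Thus $W\in\Sc+\theta\R^2$.

For the dependence on $T$ near $T_0$, freeze $a=a(T_0)$. The map
\[
(W,\lambda)\mapsto(\A_0W+\lambda\xi_2,\ \langle\xi_1,W\rangle),\qquad \Y_a^1\times\R\to\Y_a\times\R,
\]
is smooth in $T$ and invertible at $T_0$, hence nearby. Pairing with $\Lambda_0$ shows that $\lambda=0$ for our data. So $W$ is smooth in $T$ with values in $\Y^1_a$. Differentiating $W=P(\tilde g-\A_1W)$ and \eqref{inv} gives smoothness with values in $\Sc+\theta\R^2$.
\end{proof}

\subsection{The Modulation Equations}

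\begin{proof}[Proof of Theorem \ref{thm:app}]
Let $\tau=X(T)/\delta$ and $y=x-\tau$. We look for
\begin{equation}\label{ansatz}
U^a=U_{X',h(X)}(y)+\Phi(y,T)+\theta(y)S(\delta x,T),
\end{equation}
where $X=\sum_{j=0}^{N-1}\delta^jX_j$, $\Phi=\sum_{j=1}^N\delta^j\Phi_j$ and $S=\sum_{j=1}^N\delta^jS_j$. Each $\Phi_j(T)$ will lie in $\Sc$, and each $S_j$ will be smooth with compact support in $\bar x$. The residual $U^a_t+\partial_x\N(U^a,h_\delta)$ equals $I+\theta O$. Here $O$ is the residual of $S(\delta x,\delta t)$ alone, and
\[
I=(\delta\partial_T-X'\partial_y)\big(U_{X',h(X)}+\Phi\big)-X'\theta'S+\partial_y\N(U^a,h_\delta)-\theta\,\partial_y\N(S,h_\delta).
\]

\emph{Expansion of the residuals.} By translation invariance,
\[
O=\delta(S_T+\partial_{\bar x}\mathsf n),\qquad \mathsf n(\bar x,T)=\N\big(S(\bar x+\delta\,\cdot,T),\,h(\bar x+\delta\,\cdot)\big)(0).
\]
The $\delta$-derivatives of the arguments grow only polynomially in space. Lemma \ref{lem:ell}(b), with weights of arbitrarily small rate, therefore shows that $\mathsf n$ is smooth in $(\bar x,T,\delta)$ near $\delta=0$. Its coefficient of $\delta^j$ is $\mathbb A(h)S_j$ plus a differential expression in $h,S_1,\dots,S_{j-1}$, which vanishes where $S_1,\dots,S_{j-1}$ do.

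In the same way, with $\delta x=X+\delta y$, the function $I$ is smooth in $(T,\delta)$ with values in $\Sc$. To obtain its decay as $y\to+\infty$, compare $\N(U^a,h_\delta)$ with $\N(0,h_\delta)=0$ using the weight $1+e^{\kappa y}$. As $y\to-\infty$, compare it with $\N(S,h_\delta)$ using $1+e^{-\kappa y}$.

Let $I_j$ be the coefficient of $\delta^j$ in $I$, and put $s_j(T)=S_j(X_0(T),T)$. The profile $U_{X',h(X)}$ is an exact solitary wave for any $X$. So $I/\delta$ is a smooth function of $\delta$, $X$, $X'$, $X''$, $\Phi/\delta$ and $S/\delta$. Consequently $I_0=0$ and
\begin{equation}\label{Ij}
I_j=\partial_y\big(d\N(U^0,D)-v\big)(\Phi_j+\theta s_j)+g_j ,
\end{equation}
where $g_j\in\Sc$ depends only on the $X_i,\Phi_i,S_i$ with $i<j$. For $j\ge2$ it is affine in $(X_{j-1},X_{j-1}',X_{j-1}'')$, and the coefficient of $X_{j-1}''$ is $\partial_vU^0$.

\emph{First order.} We have $g_1=\partial_TU^0+h'(X_0)\,\partial_y\,d_D\N[y]$. Translation invariance of $\Ha$ gives $d_Ud_D\Ha[\partial_yU^0,y]=-d_D\Ha[1]$. Since $\nabla\Ha=vJU^0$ at the solitary wave,
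\[
\langle\nabla\Ha,g_1\rangle=\langle\nabla\Ha,\partial_TU^0\rangle+v\,h'(X_0)\,d_D\Ha[1]=\frac d{dT}\E(v,D).
\]
This vanishes by \eqref{path}, so Lemma \ref{lem:flat}(c) gives $\Phi_1$ and $s_1$ with $I_1=0$. Integrating \eqref{Ij} in $y$ yields the boundary condition in \eqref{shelf}.

\emph{Induction.} For $j\ge2$, the condition $\langle\nabla\Ha,g_j\rangle=0$ is a linear second-order ODE for $X_{j-1}$ with leading coefficient $\partial_v\E>0$. We solve it with zero initial data. Lemma \ref{lem:flat}(c) then gives $\Phi_j$ and $s_j$ with $I_j=0$.

For each $j\ge1$, once $s_j$ is known, we set the coefficient of $\delta^{j+1}$ in $O$ equal to zero in the region $\bar x\le X_0(T)$. This is a linear hyperbolic system for $S_j$ with speeds $\pm\sqrt{h}$. Both families of characteristics enter through the boundary, because $X_0'>\sqrt{h(X_0)}$. We solve it with boundary value $s_j$ and zero initial value. Since $h=1$ near $(-\infty,0]$, all corrections vanish for small $T$. So there is no compatibility condition, and $S_j$ is smooth with bounded support. We extend it smoothly to $\bar x>X_0(T)$, keeping it compactly supported and zero for small $T$.

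\emph{Conclusion.} Now $I=O(\delta^{N+1})$ in $\Sc$. The coefficients of $O$ up to order $N+1$ vanish for $\bar x\le X_0$, so they are $O(\delta^\infty)$ on the support of $\theta$. Hence $\theta O=O(\delta^{N+2})$ in every $W^{n,\infty}$. By Lemma \ref{lem:ell}(b), $O$ also decays exponentially in $x$ outside an interval of length $O(1/\delta)$. This gives the residual bound in \eqref{app}. The other bounds in \eqref{app}, the estimate \eqref{main1} and the equality $U^a(0)=U_c$ can be read from \eqref{ansatz}.
\end{proof}

\section{Stability and the Proof of Theorem \ref{thm:stab}}

Throughout this section $(U^a,\tau)$ is an approximate solution, $y=x-\tau(t)$, and $U$ is a smooth solution of \eqref{WW} on $[0,t_1]\subset[0,T_1/\delta]$ with
\begin{equation}\label{boot}
\|U-U^a\|_{\V^{k-1/2}}\le\delta .
\end{equation}
The operators $\A$, $\K$ and $\Gamma$ are taken at $U$, and $\bar u$ is its velocity field. Constants $C$ may depend on $h$, $\eps$ and $T_1$. Constants $C_*$ may also depend on the approximate solution and on a length $L$ introduced below. No constant depends on $\delta$ or $t_1$, and $\delta$ is always small enough.

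Put $\varpi=\sigma+C_*\delta$. By \eqref{app}, \eqref{par} and \eqref{boot}, we have $|\partial_x^jU|\le C_0\varpi$ for $j\le k-3$. Apply Lemma \ref{lem:ell}(b) with the weight $1/\varpi$. It gives
\begin{equation}\label{coef}
|\bar u|+|\nabla\bar u|+\sum_{j\le3}|\partial_x^j(Z,B,\ta-1,\ta_t)|\le C_0\varpi .
\end{equation}
Also $|h_\delta-D(T)|\le C_*\delta\langle y\rangle$. Changing first $U$ and then the bottom, we find for the quantities $\G$ of that lemma
\begin{equation}\label{close}
\|\G(U,h_\delta)-\G(U^0,D)\|_{H^3}\le C_*\delta^{1/2}.
\end{equation}

For $W=(\zeta,\omega)$, let $u$ be the velocity field in $\Omega(t)$ generated by $\omega$ through \eqref{stream}. For a function $\mu(y)$ define
\[
E_\mu=\frac12\iint_{\Omega}\mu|u|^2+\frac12\int\mu\,\ta\,\zeta^2 ,
\]
and let $E_\mu(\cdot,\cdot)$ be the associated bilinear form. For a weight $\rho$, Lemma \ref{lem:ell}(a) shows that $E_{\rho^2}$ is equivalent to $\|\rho W\|_\Y^2$.

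\begin{lemma}\label{lem:energy}
Let $W$ be a smooth solution of $W_t=\A W+f$, and let $\mu$ be a bounded weight. Let $q$ be the harmonic function which equals $\ta\zeta$ on the surface and has zero normal derivative on the bottom. Then
\begin{equation}\label{en}
\frac{d}{dt}E_\mu\le-\dot\tau E_{\mu'}+\iint\mu'q\,u_1+C_0E_{\varpi\mu}+2E_\mu(W,f).
\end{equation}
If $\nu$ is a bounded weight with $|\nu''|\le C_0b^2\nu$, then
\begin{equation}\label{flux}
\iint\nu q^2\le\int\big(h_\delta+C_0b^2+C_0\varpi\big)\nu\zeta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $u_f$ be the field generated by $f_2$. The fields $\bar u$, $u$ and $u_f$ are curl free, so there is a function $p$ with
\[
u_t+\bar u\cdot\nabla u+u\cdot\nabla\bar u+\nabla p=u_f .
\]
On the surface we have $\omega=u_1+\eta_xu_2$ and $\eta_t=B-Z\eta_x$, and
\[
\omega_t=u_t\cdot(1,\eta_x)+\partial_x(u_2\eta_t).
\]
The second equation of \eqref{lin} then gives $\partial_x(p-\ta\zeta)=0$ along the surface, and we normalize $p=\ta\zeta$ there. The first equation says that $u\cdot(-\eta_x,1)=\zeta_t+\partial_x(Z\zeta)-f_1$. The domain moves with $\bar u$, so integration by parts gives
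\begin{align*}
\frac{d}{dt}E_\mu={}&\frac12\iint(\bar u_1-\dot\tau)\mu'|u|^2+\frac12\int(Z-\dot\tau)\mu'\ta\zeta^2+\iint\mu'p\,u_1\\
&-\iint\mu\,u\cdot(u\cdot\nabla\bar u)+\frac12\int\mu(\ta_t+Z\ta_x-\ta Z_x)\zeta^2+2E_\mu(W,f).
\end{align*}
It remains to replace $p$ by $q$. Let $\Theta$ vanish on the surface. The field $u_t-u_f$ is divergence free and tangent to the bottom, so it is orthogonal to $\nabla\Theta$. So is $\bar u\cdot\nabla u-u\cdot\nabla\bar u$, because it is the curl of $u\times\bar u$, which vanishes on the bottom. Hence
\[
\iint\nabla(p-q)\cdot\nabla\Theta=-2\iint(u\cdot\nabla\bar u)\cdot\nabla\Theta .
\]
Lemma \ref{lem:ell}(d) and \eqref{coef} give $\iint(\mu/\varpi)(p-q)^2\le C_0E_{\varpi\mu}$, and \eqref{en} follows.

For \eqref{flux}, take $\Theta=\frac12\nu\big((\eta+h_\delta)^2-(z+h_\delta)^2\big)\ge0$, which vanishes on the surface. It satisfies $\Delta\Theta=-\nu\,(1+O(b^2+\varpi))$. Its outward normal derivative, per unit length in $x$, is $-\nu(h_\delta+O(\varpi))$ on the surface and $O(\delta)\nu$ on the bottom. Green's identity for $\Theta$ and $q^2$ gives
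\[
2\iint\Theta|\nabla q|^2+\iint\nu q^2\le\int(h_\delta+C_0\varpi)\nu\zeta^2+C_0\iint(b^2+\varpi)\nu q^2+C_0\delta\int_{\rm bottom}\nu q^2 .
\]
Near the bottom $\Theta\ge\nu/C_0$. By the trace inequality the last term is at most $2\iint\Theta|\nabla q|^2+C_0\delta\iint\nu q^2$. Finally, Lemma \ref{lem:ell}(d) bounds $\iint(b^2+\varpi)\nu q^2$ by $C_0\int(b^2+\varpi)\nu\zeta^2$.
\end{proof}

The next proposition is the quantitative stability estimate. Its exponent does not depend on the approximate solution, and this allows us to choose $N$ afterwards.

\begin{prop}\label{prop:lin}
There is an $A\ge2$, depending only on $h$, $\eps$ and $T_1$, such that every smooth solution of $W_t=\A W+f$ on $[0,t_1]$ satisfies
\[
\sup_t\|W\|_\Y\le C_*\delta^{-A}\Big(\|W(0)\|_\Y+\sup_t\|f\|_\Y\Big).
\]
\end{prop}

\begin{proof}
Fix $T_0\in[0,T_1]$. We find $\iota>0$, independent of the approximate solution, such that on any time interval $[t_0,t]$ on which $|T-T_0|\le\iota$,
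\begin{equation}\label{local}
\|W(t)\|_\Y\le C_*\delta^{-2}M,\qquad M:=\|W(t_0)\|_\Y+\sup\|f\|_\Y .
\end{equation}
Finitely many such neighborhoods cover $[0,T_1]$, so the proposition follows by composing these bounds.

Let $a$, $\A_0$, $Q$ and $\Lambda_0$ be taken at $T_0$. For $L\ge0$ put
\[
\chi=\frac1{1+e^{-b(y-L)}},\qquad \nu=(\chi^2)'=2b\chi^2(1-\chi),\qquad m=e^{ay}(1-\chi).
\]
The functions $\chi W$ and $(1-\chi)W$ are the non-localized and localized parts of the perturbation. By \eqref{par}, uniformly in $L$,
\begin{equation}\label{wts}
\tfrac12e^{-b|y|}\le m\le e^{ay},\qquad \chi\le e^{-bL}e^{by},\qquad \chi^2m^2\le Ce^{2aL}\nu .
\end{equation}

\emph{Step 1. The neutral modes.} Since \eqref{WW} is autonomous, $\Xi=\Gamma U_t$ solves \eqref{lin}. Conservation of energy gives $\langle\Lambda,\Xi\rangle=0$ and $\frac d{dt}\langle\Lambda,W\rangle=\langle\Lambda,f\rangle$. Write $\xi_1(T)$ and $\Lambda(T)$ for the values at $U^0(T)$. By \eqref{close},
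\begin{equation}\label{modes}
\|\Xi+v\,\xi_1(T)\|_\Y+\|\Lambda-\Lambda(T)\|_{H^1}\le C_*\delta^{1/2}.
\end{equation}
Choose $\varphi\in C_c^\infty(\R;\R^2)$, a function of $y$, with $\langle\varphi,\xi_1(T_0)\rangle\ne0$. For small $\iota$, $\langle\varphi,\Xi\rangle$ stays away from zero. Define $\lambda(t)$ and $\tW$ by
\[
W=\lambda\Xi+\tW,\qquad\langle\varphi,\tW\rangle=0 .
\]
Then $\tW_t=\A\tW+f-\dot\lambda\Xi$. From now on all energies are those of $\tW$, and $\rem$ denotes any term bounded by $C_*(\delta E_1+\delta^{-2}M^2)$.

Differentiating the constraint gives $\dot\lambda\langle\varphi,\Xi\rangle=\langle\varphi,(\A+\dot\tau\partial_y)\tW+f\rangle$. The operator $\K$ is symmetric, so we may move it onto $\varphi$ and use Lemma \ref{lem:ell}(a) with the weight $1/m$. Together with the energy relations above, this gives
\begin{equation}\label{lam}
\dot\lambda^2\le C\|m\tW\|^2_{\Y^{-1}}+\rem\le CE_{m^2}+\rem,\qquad \langle\Lambda,\tW\rangle^2=\rem .
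\end{equation}

\emph{Step 2. Ahead of the wave.} Take $\mu=\chi^2$ in \eqref{en}. By \eqref{flux} and $|h_\delta-D|\le C_*\delta\langle y\rangle$,
\[
\iint\nu q\,u_1\le\frac12\iint\nu\Big(\sqrt D\,|u|^2+\frac{q^2}{\sqrt D}\Big)\le(\sqrt D+C_0b^2)E_\nu+C_0E_{\varpi\nu}+\rem .
\]
We fix $\alpha$ so small that $C_0b^2\le\frac12(v-\sqrt D)$, which \eqref{par} allows. By \eqref{wts} and $8b\le d$, we have $\sigma\chi^2\le Ce^{-2bL}m^2$ and $|E_{\chi^2}(\tW,\xi_1)|\le Ce^{-2bL}E_{m^2}^{1/2}$. Using \eqref{modes} and \eqref{lam} for the forcing, we obtain
\begin{equation}\label{s2}
\frac d{dt}E_{\chi^2}+C^{-1}E_\nu\le Ce^{-2bL}E_{m^2}+\rem .
\end{equation}

\emph{Step 3. High frequencies near the wave.} Take $\mu=m^2$, so that $\mu'=2(a-b\chi)m^2$. For small $\eps$ we have $C_0\varpi\le a\dot\tau/4$, because $\sigma\le\eps^2$ and $a\ge\alpha\eps/C_0$. Also $b\chi\le a/4+C\chi^2$. By Lemma \ref{lem:ell}(d) and interpolation,
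\[
\Big|\iint\mu'q\,u_1\Big|\le C\|m\tW\|_{\Y^{-1}}^{1/2}E_{m^2}^{3/4}.
\]
The term containing $\dot\lambda\Xi$ is at most $C|\dot\lambda|E_{m^2}^{1/2}$. Young's inequality, \eqref{wts} and \eqref{lam} now give
\begin{equation}\label{s3}
\frac d{dt}E_{m^2}+C^{-1}E_{m^2}\le C\|m\tW\|_{\Y^{-1}}^2+Ce^{2aL}E_\nu+\rem .
\end{equation}

\emph{Step 4. Low frequencies near the wave.} Let $G=(1-\chi)\tW$, so that $\|G\|_{\Y_a^{-1}}=\|m\tW\|_{\Y^{-1}}$. In the moving frame $G_t=\A_0G+g$, where
\[
g=[\A_0,\chi]\tW+(1-\chi)(\A+\dot\tau\partial_y-\A_0)\tW-\dot\lambda(1-\chi)\Xi+(1-\chi)f .
\]
We estimate these terms in $\Y_a^{-1}$.
\begin{itemize}
\item Since $e^{ay}\chi'\le Ce^{aL}\nu^{1/2}$, Lemma \ref{lem:ell}(c) bounds the commutator by $Ce^{aL}E_\nu^{1/2}$.
\item The difference between $(U,h_\delta)$ and the frozen background is the sum of a part bounded by $C\iota$ and a part bounded by $C_*\delta\langle y\rangle$, and the same holds for its derivatives. Apply Lemma \ref{lem:ell}(a,b), with the weight $\sech(ay/2)$ on the second part. Since $m\cosh(ay/2)$ is bounded, the second term of $g$ is at most $C\iota E_{m^2}^{1/2}+C_*\delta E_1^{1/2}$. This term loses a derivative, which is why we work in $\Y_a^{-1}$.
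\item Since $Q\xi_1(T_0)=0$, \eqref{modes} and \eqref{wts} give $\|Q(1-\chi)\Xi\|\le C(\iota+e^{-bL})+C_*\delta^{1/2}$.
\end{itemize}
Together with \eqref{lam}, these bounds yield
\begin{equation}\label{Qg}
\|Qg\|_{\Y_a^{-1}}^2\le C(\iota+e^{-bL})^2E_{m^2}+Ce^{2aL}E_\nu+\rem .
\end{equation}

By Lemma \ref{lem:flat}(a), the functionals $\varphi$ and $\Lambda_0$ are independent on the generalized kernel. Hence
\[
\|G\|_{\Y_a^{-1}}\le C\big(\|QG\|_{\Y_a^{-1}}+|\langle\varphi,G\rangle|+|\langle\Lambda_0,G\rangle|\big).
\]
Here $\langle\varphi,G\rangle=-\langle\varphi,\chi\tW\rangle$ and
\[
\langle\Lambda_0,G\rangle=\langle\Lambda,\tW\rangle-\langle\Lambda-\Lambda_0,\tW\rangle-\langle\Lambda_0,\chi\tW\rangle .
\]
By \eqref{wts}, \eqref{modes} and \eqref{lam}, the squares of both quantities are at most $C(\iota+e^{-bL})^2E_{m^2}+\rem$.

Let $I_1$, $I_2$ and $I_3$ be the integrals over $[t_0,t]$ of $E_\nu$, $E_{m^2}$ and $\|m\tW\|^2_{\Y^{-1}}$. Put
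\[
R=\delta^{-3}M^2+\delta\int_{t_0}^tE_1 ,
\]
so that initial values and integrals of $\rem$ are at most $C_*R$. Duhamel's formula for $QG$, Lemma \ref{lem:flat}(b), \eqref{Qg} and Young's convolution inequality give
\begin{equation}\label{s4}
I_3\le C(\iota+e^{-bL})^2I_2+Ce^{2aL}I_1+C_*R .
\end{equation}

\emph{Step 5. Conclusion.} Integrating \eqref{s2} and \eqref{s3} gives
\[
I_1\le Ce^{-2bL}I_2+C_*R,\qquad I_2\le CI_3+Ce^{2aL}I_1+C_*R .
\]
With \eqref{s4} we obtain $I_2\le C(\iota^2+e^{-2(b-a)L})I_2+C_*R$. The constant $C$ depends on neither $L$ nor the approximate solution. Choosing $L$ large and $\iota$ small, we get $I_2\le C_*R$.

Finally take $\mu=1$ in \eqref{en}. By \eqref{modes}, \eqref{lam} and $\sigma\le Cm^2$, we have $\frac d{dt}E_1\le CE_{m^2}+\rem$. Thus $E_1(t)\le C_*R$. Since $\delta(t-t_0)\le T_1$, Gronwall's inequality gives $E_1+I_2\le C_*\delta^{-3}M^2$. Integrating $\dot\lambda$ with \eqref{lam} and the Cauchy--Schwarz inequality gives $|\lambda|\le C_*\delta^{-2}M$. This proves \eqref{local}.
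\end{proof}

We now bound the highest derivatives of the solution.

\begin{lemma}\label{lem:top}
If $\|U(0)\|_{H^k}\le C_*$, then $\|U(t)\|_{\V^k}\le C_*\delta^{-1}$ on $[0,t_1]$.
\end{lemma}

\begin{proof}
By \eqref{app} and \eqref{boot}, $\|U\|_{\V^{k-1/2}}\le C_*$. Let $F=-\partial_x\N$ and $W_j=\Gamma\partial_x^jU$. Differentiate \eqref{WW} $k$ times, treating $F$ as a translation-invariant function of $\bU$. This gives $\partial_tW_k=\A W_k+f$ with
\[
f=k\,\Gamma[\partial_x,dF]\partial_x^{k-1}U+\Gamma f_0 ,
\]
where $dF$ is the derivative in $U$. The term $f_0$ is a sum of multilinear expressions in derivatives of $h_\delta$ and in derivatives of $U$ of order at most $k-2$.

We first bound $f_0$. Terms that contain only derivatives of $h_\delta$ are bounded in $H^1$ by Lemma \ref{lem:ell}(b), since $F(0,D)=0$. In any other term, single out a derivative $\partial_x^iU$ of highest order. It is bounded in $H^{3/2}\times H^{1/2}$. The other derivatives of $U$ have order at most $k/2$, so they are bounded in $W^{r+3,\infty}$. The term is thus a derivative of the operator $dF$, in these smooth directions, applied to $\partial_x^iU$. By \eqref{dN} and Lemma \ref{lem:ell}, such an operator maps $H^{3/2}\times H^{1/2}$ to $H^{1/2}\times H^{-1/2}$. Hence $\|\Gamma f_0\|_\Y\le C_*$.

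For the first term of $f$, let $\Gamma V=(\zeta,\omega)$ and $\K'=[\partial_x,\K]=d\K[\partial_x\bU]$. Differentiating the coefficients in \eqref{dN}, we find that the terms of order two cancel:
\[
\Gamma[\partial_x,dF]V=-\partial_x\begin{pmatrix}\K'\omega-\K\partial_x(B_x\zeta)+Z_x\zeta\\ Z_x\omega+B_x\partial_x\K\omega+2B_xZ_x\zeta\end{pmatrix}.
\]
Every term carries a coefficient of size $\varpi$. By \eqref{coef} and Lemma \ref{lem:ell}(a),
\[
\|\varpi^{-1/2}\Gamma[\partial_x,dF]V\|_\Y\le C_0\|\varpi^{1/2}\Gamma V\|_{\Y^1}.
\]
Take $V=\partial_x^{k-1}U$. Both $W_{k-1}$ and $\partial_xW_{k-1}-W_k=-(0,\partial_x(B_x\partial_x^{k-1}\eta))$ are bounded by $C_*$ in $\Y$. So the right side is at most $C_0\|\varpi^{1/2}W_k\|_\Y+C_*$.

Now apply \eqref{en} to $W_k$ with $\mu=\exp(C_1\int_{-\infty}^y\sigma)$, where $C_1$ depends only on $h$. For small $\eps$ this is a weight with $1\le\mu\le2$. By Lemma \ref{lem:ell}(d), the flux term is at most $C\|\partial_x^k\eta\|_{H^{-1/2}}E_\mu^{1/2}\le C_*E_\mu^{1/2}$. Therefore
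\[
\frac d{dt}E_\mu\le-\dot\tau C_1E_{\sigma\mu}+C_0E_{\sigma\mu}+C_*\delta E_\mu+C_*E_\mu^{1/2}.
\]
Choose $C_1$ so that $\dot\tau C_1\ge C_0$. Gronwall's inequality gives $E_\mu^{1/2}\le C_*\delta^{-1}$. The lemma follows, since $\|\partial_x^kU\|_{\V^0}\le C\|W_k\|_\Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
Let $A$ be given by Proposition \ref{prop:lin}, and take $N\ge A+2k(A+3)$. Put $V=U^a-U$. Consider any interval $[0,t_1]\subset[0,T_1/\delta]$ on which $U$ exists and
\begin{equation}\label{boot2}
\|V\|_{\V^{k-1/2}}\le\delta^{A+1}.
\end{equation}
Then \eqref{boot} holds. The function $W=\Gamma V$ solves $W_t=\A W+f$. By Taylor's formula, Lemma \ref{lem:ell}(b) and \eqref{app},
\begin{align*}
\|f\|_\Y&\le C\|V\|_{H^{r+3}}^2+C_*\delta^N\le C\|V\|_{H^{-1}}\|V\|_{H^{2r+7}}+C_*\delta^N\\
&\le C\delta^{A+1}\|W\|_\Y+C_*\delta^N .
\end{align*}
Proposition \ref{prop:lin} now gives $\|V\|_{\V^0}\le C\|W\|_\Y\le C_*\delta^{N-A}$. Lemma \ref{lem:top} gives $\|V\|_{\V^k}\le C_*\delta^{-1}$. Interpolating between the two,
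\[
\|V\|_{\V^{k-1/2}}\le C_*\,\delta^{(N-A)/(2k)-1}\le C_*\delta^{A+2},
\]
which improves \eqref{boot2} for small $\delta$. While \eqref{boot2} holds, $U$ is bounded in $H^{k-2}$, and by \eqref{coef} the depth and $\ta$ have positive lower bounds. By {\bf P3} and continuity, the solution exists and satisfies \eqref{boot2} on all of $[0,T_1/\delta]$.
\end{proof}

\appendix
\section{Uniform Bounds for the Elliptic Problems}

\begin{proof}[Proof of Lemma \ref{lem:ell}]
The substitution $z=-D+(\eta+D)z'$ maps $\Omega$ to the strip $\R\times(0,1)$. It turns the Dirichlet form into $\iint\mathsf A\nabla\Psi\cdot\nabla\Theta$, where $\mathsf A$ is a smooth, uniformly positive matrix function of $(z',\eta,D,\eta_x,D_x)$. Consider the problem
\begin{equation}\label{var}
\iint\mathsf A\nabla\Psi\cdot\nabla\Theta=\iint(G\cdot\nabla\Theta+g\Theta)+\langle\omega,\Theta|_{z'=1}\rangle ,
\end{equation}
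where $\Psi$ and the test functions $\Theta$ vanish on one given side of the strip. For compactly supported data it is solved by the Lax--Milgram lemma. Take $\Theta=\rho^2\Psi$, first for bounded $\rho$ and then in general by truncation. The term on the left that contains $\rho'$ is at most $C_0\kappa\|\rho\Psi\|\,\|\rho\nabla\Psi\|$. Poincar\'e's inequality absorbs it when $\kappa\le\kappa_0$. Thus
\begin{equation}\label{wLM}
\|\rho\Psi\|_{H^1}\lesssim\|\rho G\|_{L^2}+\|\rho g\|_{L^2}+\|\rho\omega\|_{H^{-1/2}} .
\end{equation}
This extends the solution operator to the weighted spaces. The function $\rho\Psi$ solves a problem of the same form, so elliptic regularity gives \eqref{wLM} with any number of further derivatives on both sides. To obtain supremum norms, multiply $\rho$ by $\sech(\kappa(x-x_0))$ with $\kappa$ small, use Sobolev embedding, and take the supremum over $x_0$. This costs a fixed number of derivatives.

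Part (a) with $j=0$ follows by taking traces and interpolating. The lower bound for $\|\rho\nabla\Psi\|$ comes from testing \eqref{var} with $\rho\Theta$. A derivative of $\Psi$ with respect to $\bU$ solves \eqref{var} with $G$ a sum of products of derivatives of $\mathsf A$ and lower derivatives of $\nabla\Psi$. Each direction $\bV_i$ occurs once in each product, so its weight can be placed on the factor that contains it. We estimate one factor in $L^p$ and the rest in $L^\infty$, and induct on $j$. This proves (a). It also proves (b), because the quantities there are smooth pointwise functions of $\bU$, of $\Psi$, and of finitely many of their derivatives.

For (c), let $\Psi[\omega]$ denote the solution of \eqref{stream} with datum $\omega$. The difference $\chi\Psi[\omega]-\Psi[\chi\omega]$ solves the variational problem in $\Omega$ with right side $\iint\chi'(\Psi\Theta_x-\Psi_x\Theta)$, where $\Psi=\Psi[\omega]$. Apply \eqref{wLM} to this difference with weight $\rho$, and to $\Psi$ with weight $\rho\chi'$.

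The first statement in (d) is \eqref{wLM}. For the second, solve $\Delta\Theta=\rho^2q$ with $\Theta=0$ on the surface and zero normal derivative on the bottom. Then $\|\Theta/\rho\|_{H^2}\lesssim\|\rho q\|_{L^2}$, and Green's identity gives
\[
\|\rho q\|_{L^2}^2=\int g\,(\Theta_z-\eta_x\Theta_x)\big|_{z=\eta}\,dx\lesssim\|\rho g\|_{H^{-1/2}}\|\rho q\|_{L^2}.\qedhere
\]
\end{proof}

\end{document}
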